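# Strongly regular graphs and finite groups of logarithmic Weisfeiler–Leman dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weisfeiler–Leman dimension is unbounded on strongly regular graphs and on finite groups. For fixed $q$, the largest dimension of a strongly regular graph with the parameters of the complement of $\mathsf{Sp}(2d,q)$ is $\Theta(d)$. The largest dimension of a group of order $p^N$ is $\Theta(N)$, already for groups of class 2. The graphs are obtained by regluing a Hoffman coclique to a divisible design graph, as in the work of Gavrilyuk and Kabanov. The groups are obtained by an analogous regluing of two modules.

## 1. Introduction

The $k$-dimensional Weisfeiler–Leman algorithm ($k$-WL) is the basic combinatorial isomorphism test. The *WL dimension* of a graph or group is the least $k$ for which $k$-WL distinguishes it from every non-isomorphic one. A class of bounded WL dimension has a polynomial-time isomorphism test. Cai, Fürer and Immerman [CFI] constructed graphs of unbounded WL dimension. Their examples are not strongly regular, and the question has remained open for two classical hard cases of isomorphism testing.

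**Strongly regular graphs.** Two strongly regular graphs with the same parameters are not distinguished by 2-WL. Douglas [Do] asked whether graphs that defeat higher dimensions can be strongly regular. The lower bounds known to us are all constants. Babai's method [Ba] gives a logarithmic upper bound when the edge density is bounded away from 0 and 1. Cai, Guo, Gavrilyuk and Ponomarenko [CGGP] found a large family of Fon-Der-Flaass graphs of dimension at most 4. They remarked that in their examples strong regularity and large dimension lie at opposite extremes.

**Groups.** Brachter and Schweitzer [BS] introduced the WL dimension of groups, and with it the problem of whether it is bounded. They showed that the groups they build from the graphs of [CFI] are distinguished already in dimension 3. Every group $G$ has dimension $O(\log|G|)$. Grochow and Levet [GL2] record as open whether $o(\log|G|)$ always suffices. Growing lower bounds were known for weaker invariants: subgroup profiles [GG, Wi] and the count-free variant of WL [GL1]. We know of no earlier superconstant lower bound for WL itself.

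We settle both problems. We write $\equiv_k$ for equivalence in the bijective $k$-pebble game of Section 2. Structures that are $\equiv_{k+1}$-equivalent are not distinguished by $k$-WL.

**Theorem A.** *Let $q$ be a prime power, let $d\ge1000$, and put $k=\lfloor d/40\rfloor+1$ and $\nu=(q^{2d}-1)/(q-1)$. There are at least $q^{q^{d/20}}$ pairwise non-isomorphic, pairwise $\equiv_k$-equivalent strongly regular graphs with parameters*
$$\big(\nu,\ q^{2d-1},\ (q-1)q^{2d-2},\ (q-1)q^{2d-2}\big).\tag{1}$$
*In particular, they have WL dimension greater than $d/40$. Every strongly regular graph with parameters (1) has WL dimension at most $4q\ln\nu+2$.*

The upper bound is Babai's argument. It shows that for fixed $q$ the lower bound has the optimal order, $\log\nu$.

**Theorem B.** *Let $p$ be a prime, $k\ge1$ and $N\ge10^5k$. There are at least $p^{N^3/(10^5k)}$ pairwise non-isomorphic, pairwise $\equiv_k$-equivalent groups of order $p^N$. They have nilpotency class 2, and exponent $p$ if $p$ is odd and exponent 4 if $p=2$. Consequently, the largest WL dimension of a group of order $p^N$ is $\Theta(N)$.*

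There are $p^{(2/27+o(1))N^3}$ groups of order $p^N$ [Hi, Si]. So for each fixed $k$, the size of a single $\equiv_k$-class can be a fixed positive power of the total number of groups.

Section 5 gives consequences for Latin square graphs, symmetric designs and coloured abelian groups. We have not optimized the constants.

**Method and credit.** Gavrilyuk and Kabanov [GK], extending [Ka], describe the strongly regular graphs that split into a divisible design graph and a Hoffman coclique. The two parts are glued along an *arbitrary* bijection from the classes of the first part to the blocks of a symmetric design on the second. For classical polar graphs, the same operation appears in the complement in [BIK], following Kantor.

We keep both parts fixed and store the right-hand side of a linear system in the gluing. The unknown is a matrix, and a few vertices see only low-rank linear forms in it. If the system expands in the rank metric, then all right-hand sides look alike. Theorem B does not logically depend on [GK], but it follows the same plan with two modules as the fixed parts.

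Using linear systems against counting logic goes back to [CFI, ABD]. The weight-gap argument in Lemma 1 adapts a standard idea from proof complexity [BW, Gr]. The counting of groups follows Higman [Hi].

## 2. The game and two lemmas

The *bijective $k$-pebble game* is played on two finite relational structures $\mathfrak A,\mathfrak B$ of equal size, with $k$ pairs of pebbles that start off the board. A round has three steps:

1. Spoiler picks up a pair of pebbles.
2. Duplicator chooses a bijection $\theta:\mathfrak A\to\mathfrak B$.
3. Spoiler places the pair on $(\alpha,\theta(\alpha))$ for some $\alpha$.

Spoiler wins if the pebbled pairs fail to define an isomorphism between the induced substructures. We write $\mathfrak A\equiv_k\mathfrak B$ if Duplicator can avoid this forever.

We take the WL dimension of $\mathfrak A$ to be the least $k$ such that $\mathfrak A\equiv_{k+1}\mathfrak B$ implies $\mathfrak A\cong\mathfrak B$. For graphs this is the usual notion [CFI, He]. A group is regarded as a structure with the ternary relation $gg'=g''$. Up to an additive constant, this gives Version I of [BS]. The three versions defined in [BS] are shown there to agree up to constant factors, so the bound $\Theta(N)$ holds for all of them.

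Our main tool uses the following data. All vector spaces are finite-dimensional over a finite field $\mathbb F$.

- Structures $\mathfrak A,\mathfrak B$ on the same finite set $\Omega$, and integers $k,t\ge1$.
- A vector space $\mathcal S$ whose additive group acts on $\Omega$ by permutations $\sigma_s$.
- For each $\alpha\in\Omega$, a subspace $W_\alpha$ of the dual space $\mathcal S^*$. For $X\subseteq\Omega$ put $W_X=\sum_{\alpha\in X}W_\alpha$.
- A vector space $\mathcal Z$ with linear maps $L:\mathcal Z\to\mathcal S^*$ and $\gamma:\mathcal Z\to\mathbb F$.
- A function $\operatorname{wt}:\mathcal Z\to\mathbb Z_{\ge0}$ that vanishes exactly at $0$ and satisfies $\operatorname{wt}(aZ+bZ')\le\operatorname{wt}(Z)+\operatorname{wt}(Z')$ for all $a,b\in\mathbb F$.

Each $Z\in\mathcal Z$ represents the equation $(LZ)(s)=\gamma(Z)$ in the unknown $s\in\mathcal S$. Call $s$ *good for $X$* if it satisfies this equation for every $Z$ with $\operatorname{wt}(Z)\le t$ and $LZ\in W_X$.

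**Lemma 1.** *Suppose that the following hold for all $\alpha\in\Omega$ and all $X\subseteq\Omega$ with $|X|\le k$.*

- **(a)** *$W_\alpha$ depends only on the $\mathcal S$-orbit of $\alpha$. If $W_\alpha$ annihilates $s$, then $\sigma_s(\alpha)=\alpha$.*
- **(b)** *If $1\le\operatorname{wt}(Z)\le t$, then $LZ\ne0$. If $t<\operatorname{wt}(Z)\le2t$, then $LZ\notin W_X$.*
- **(c)** *If $s$ is good for $X$, then $\sigma_s|_X$ is a partial isomorphism from $\mathfrak A$ to $\mathfrak B$.*

*Then $\mathfrak A\equiv_k\mathfrak B$.*

*Proof.* We first prove an extension property: if $X\subseteq X'$, $|X'|\le k$ and $s$ is good for $X$, then some $s'$ is good for $X'$ and satisfies $\sigma_{s'}|_X=\sigma_s|_X$.

Let
$$D=\{Z\in\mathcal Z:\operatorname{wt}(Z)\le t,\ LZ\in W_{X'}\}.$$
A linear combination of two elements of $D$ has weight at most $2t$, and $L$ maps it into $W_{X'}$. By (b), its weight is at most $t$. Thus $D$ is a subspace.

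Consider the linear form $(\omega,Z)\mapsto\omega(s)+\gamma(Z)$ on $W_X\oplus D$. Suppose that $\omega+LZ=0$. Then $LZ\in W_X$, so $\gamma(Z)=(LZ)(s)=-\omega(s)$ because $s$ is good for $X$. Hence
$$\omega+LZ\longmapsto\omega(s)+\gamma(Z)$$
is a well-defined linear form on $W_X+L(D)$. Extend it to $\mathcal S^*$. The extension is evaluation at some $s'\in\mathcal S$, and $s'$ is good for $X'$ by construction. Since $W_X$ annihilates $s'-s$, condition (a) gives $\sigma_{s'}|_X=\sigma_s|_X$. This proves the extension property.

Duplicator maintains the following invariant. If $X$ is the set pebbled in $\mathfrak A$, then there is an $s$, good for $X$, such that every pebbled pair has the form $(\alpha,\sigma_s(\alpha))$. By (c), she does not lose while this holds. It holds initially, since by (b) every $s$ is good for $\varnothing$. Picking up a pair of pebbles preserves it.

After a pair has been picked up, we have $|X|\le k-1$. By (a), the space $W_{X\cup\{\alpha\}}$ is the same for all $\alpha$ in an $\mathcal S$-orbit $O$. So there is one element $s_O$ that is good for all the sets $X\cup\{\alpha\}$ with $\alpha\in O$ and satisfies $\sigma_{s_O}|_X=\sigma_s|_X$. Duplicator plays the map that equals $\sigma_{s_O}$ on each orbit $O$. It permutes every orbit, so it is a bijection. If Spoiler chooses $\alpha\in O$, the invariant holds with $s_O$. ∎

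**Lemma 2.** *Let $1\le\rho\le m$ and $0<\varepsilon\le1$. The probability that $\rho$ independent uniform vectors in $\mathbb F_q^m$ span a space of dimension at most $(1-\varepsilon)\rho$ is at most $2^\rho q^{-\varepsilon\rho(m-\rho)}$.*

*Proof.* In this event, at least $\varepsilon\rho$ of the vectors lie in the span of their predecessors. There are at most $2^\rho$ choices for the set of their indices. Given its predecessors, a vector lies in their span with probability at most $q^{\rho-m}$. ∎

## 3. Strongly regular graphs: proof of Theorem A

### 3.1 Regluing the coclique

Let $\mathbb F=\mathbb F_q$ and $V=\mathbb F^d$. Let $\Omega$ be the set of projective points $[v,f]$ of $V\oplus V^*$, so $|\Omega|=\nu$. Let $C$ consist of the points $[0,g]$, and put $\Delta=\Omega\setminus C$. The set $\Delta$ is partitioned into classes $\{[v,f]:f\in V^*\}$ of size $q^d$, one for each projective point $[v]$ of $V$.

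Let $\phi$ be a permutation of $V$ with $\phi(av)=a\phi(v)$ for all $a\in\mathbb F$. Define a graph $\Gamma_\phi$ on $\Omega$ as follows.

- The set $C$ is a coclique.
- Two points $[v,f],[v',f']\in\Delta$ are adjacent if and only if $f(v')\ne f'(v)$.
- Points $[v,f]\in\Delta$ and $[0,g]\in C$ are adjacent if and only if $g(\phi(v))\ne0$.

This is Construction 1 of [GK], with divisible design graph $\Delta$ and Hoffman coclique $C$. For completeness we verify the case of their theorem that we need.

**Lemma 3** ([Ka, GK]). *The graph $\Gamma_\phi$ is strongly regular with parameters (1).*

*Proof.* For $\phi=\mathrm{id}$ it is the complement of the symplectic graph. There the neighbourhoods are complements of distinct hyperplanes, which gives (1).

The sets $\{[0,g]:g(v)\ne0\}$ are the blocks of a symmetric 2-design on $C$, and $\phi$ only changes the bijection from classes to blocks. So it changes neither the degrees, nor the number of common neighbours of two vertices in $\Delta$, nor that of two vertices in $C$.

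Finally, a vertex of $\Delta$ has $(q-1)q^{d-1}$ neighbours in every class, and the neighbourhood of a vertex of $C$ is a union of $q^{d-1}$ classes. Two such vertices therefore have $(q-1)q^{2d-2}$ common neighbours. ∎

### 3.2 The gluings

Put $n=\lfloor(d-1)/2\rfloor$ and $K=\lfloor q^{n/8}/4\rfloor$. Since $d\ge1000$, we have $8k\le n/2$.

**Lemma 4.** *There are nonzero, pairwise non-proportional column vectors $y_1,\dots,y_K\in\mathbb F^n$ such that*
$$\operatorname{rank}\Big(\sum_iZ_i\,y_iy_i^{\mathsf T}\Big)>\rho/2\tag{2}$$
*for every $Z\in\mathbb F^K$ of Hamming weight $\rho$ with $1\le\rho\le8k$.*

*Proof.* Choose the vectors independently and uniformly. By Lemma 2, the probability that some $\rho$ of them, with $1\le\rho\le8k$, span a space of dimension at most $3\rho/4$ is at most
$$\sum_{\rho=1}^{8k}K^\rho2^\rho q^{-\rho n/8}\le\sum_{\rho=1}^{8k}2^{-\rho}<1.$$
Fix a choice for which this does not happen. The cases $\rho=1,2$ show that the vectors are nonzero and pairwise non-proportional.

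The matrix in (2) equals $YDY^{\mathsf T}$, where $D$ is an invertible diagonal $\rho\times\rho$ matrix and $\operatorname{rank}Y>3\rho/4$. By Sylvester's inequality, its rank is at least $2\operatorname{rank}Y-\rho>\rho/2$. ∎

Write vectors of $V=\mathbb F^n\oplus\mathbb F^n\oplus\mathbb F^{d-2n}$ as $v=(x,y,z)$. Fix a nonzero vector $e$ in the third summand. For $c\in\mathbb F^K$ define
$$h_c(x,y,z)=\begin{cases}y_i^{\mathsf T}x+ac_i&\text{if }y=ay_i\text{ with }a\ne0,\\0&\text{otherwise,}\end{cases}\qquad\phi_c(v)=v+h_c(v)e.$$
The function $h_c$ is well defined by Lemma 4, and $h_c(av)=ah_c(v)$ for all $a\in\mathbb F$. Since $h_c$ does not depend on $z$, the map $\phi_c$ is a permutation. So $\Gamma_c:=\Gamma_{\phi_c}$ is strongly regular with parameters (1).

### 3.3 All these gluings are equivalent

**Proposition 5.** *$\Gamma_c\equiv_k\Gamma_{c'}$ for all $c,c'\in\mathbb F^K$.*

*Proof.* We apply Lemma 1. Let $\mathcal S=\mathbb F^{n\times n}$. Identify $\mathcal S^*$ with $\mathbb F^{n\times n}$ by letting $E$ act as $S\mapsto\operatorname{tr}(SE)$. Define
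$$\tau_S(x,y,z)=(x+Sy,y,z),\qquad\sigma_S[v,f]=[\tau_Sv,\ f\circ\tau_S^{-1}].$$
This is an action of $\mathcal S$ on $\Omega$. If we write $f=(\xi,\eta,\zeta)$ as a triple of row vectors, then $f\circ\tau_S^{-1}=(\xi,\eta-\xi S,\zeta)$.

For $\alpha=[(x,y,z),(\xi,\eta,\zeta)]$, put
$$W_\alpha=\{y\,b^{\mathsf T}+b'\xi:\ b,b'\in\mathbb F^n\}.$$
This does not depend on the chosen representative of $\alpha$. Let $\mathcal Z=\mathbb F^K$ with the Hamming weight, let $t=4k$, and put
$$LZ=\sum_iZ_i\,y_iy_i^{\mathsf T},\qquad\gamma(Z)=\sum_iZ_i(c_i-c'_i).$$

(a) The action does not change $y$ or $\xi$, so $W_\alpha$ is constant on orbits. If $W_\alpha$ annihilates $S$, then $Sy=0$ and $\xi S=0$. Hence $\sigma_S(\alpha)=\alpha$.

(b) If $|X|\le k$, every matrix in $W_X$ has rank at most $2k$. By (2), $LZ\ne0$ when $1\le\operatorname{wt}(Z)\le4k$, and $\operatorname{rank}LZ>2k$ when $4k<\operatorname{wt}(Z)\le8k$.

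(c) Every $\sigma_S$ preserves $C$, preserves $\Delta$, and preserves adjacency and non-adjacency inside each of them. Let $S$ be good for $X$, and let $[v,f]\in X\cap\Delta$ with $v=(x,y,z)$. We claim that
$$h_{c'}(\tau_Sv)=h_c(v).\tag{3}$$
Both sides vanish unless $y=ay_i$ with $a\ne0$. In that case $y_iy_i^{\mathsf T}\in W_X$. Goodness, applied to the $i$th unit vector of $\mathcal Z$, gives $y_i^{\mathsf T}Sy_i=c_i-c'_i$. Therefore
$$h_{c'}(\tau_Sv)=y_i^{\mathsf T}(x+aSy_i)+ac'_i=y_i^{\mathsf T}x+ac_i=h_c(v).$$
Since $\tau_Se=e$, equation (3) gives $\phi_{c'}(\tau_Sv)=\tau_S\phi_c(v)$. So for every $g\in V^*$,
$$(g\circ\tau_S^{-1})\big(\phi_{c'}(\tau_Sv)\big)=g(\phi_c(v)).$$
Thus $\sigma_S$ also preserves adjacency and non-adjacency between $[v,f]$ and $C$. ∎

### 3.4 Few of the gluings are isomorphic

Distinct vectors $c$ give distinct edge sets on $\Omega$. Indeed, for $v=(0,y_i,0)$, the neighbours in $C$ of the class of $[v]$ determine the point $[v+c_ie]$, and hence $c_i$.

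Call $[(x,y,z),f]\in\Delta$ *stable* if $y$ is not a nonzero multiple of any $y_i$. A stable vertex has the same neighbourhood in all the graphs $\Gamma_c$. The number of vertices that are not stable, including those of $C$, is at most
$$q^d+Kq^{d-n}q^d\le q^{2d-2}.$$

Say that a vertex *separates* two vertices if it is adjacent to exactly one of them. By (1), any two distinct vertices are separated by exactly $2q^{2d-2}$ vertices. In $\Gamma_c$, at least $q^{2d-2}>\nu/(2q)$ of these are stable.

Choose $\ell=\lceil4q\ln\nu\rceil$ vertices independently and uniformly. The expected number of pairs not separated by a chosen stable vertex is at most $\binom\nu2\exp(-\ell/(2q))<1$. So there is a set $R$ of at most $\ell$ stable vertices such that every vertex is determined by its neighbours in $R$. These neighbours do not depend on $c$.

It follows that an isomorphism $\Gamma_c\to\Gamma_{c'}$ fixing $R$ pointwise is the identity, and then $c=c'$. So if isomorphisms from $\Gamma_c$ and $\Gamma_{c'}$ to one graph agree on $R$, then $c=c'$. Each isomorphism type therefore occurs for at most $\nu^\ell$ vectors $c$.

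We have $\nu\le q^{2d}$ and $\ell\le8dq^2$, so $\nu^\ell\le q^{16d^2q^2}$. For $d\ge1000$,
$$K\ge q^{(d-2)/16-2}-1\ge2q^{d/20},\qquad48d^2q^2\le q^{8+2\log_2d}\le q^{d/20}.\tag{4}$$
Hence there are at least $q^{K-16d^2q^2}\ge q^{q^{d/20}}$ isomorphism types. Together with Proposition 5, this proves the lower bound.

For the upper bound, let $\Gamma$ be any strongly regular graph with parameters (1). The same random choice gives a set of at most $\ell$ vertices separating all pairs. Spoiler pebbles this set. From then on Duplicator's bijection must preserve adjacency to the pebbled vertices, so at most one bijection is available to her. If it is not an isomorphism, Spoiler wins with two more pebble pairs. Thus $\Gamma$ has dimension at most $\ell+1\le4q\ln\nu+2$. This completes the proof of Theorem A. ∎

## 4. Groups: proof of Theorem B

Let $\mathbb F=\mathbb F_p$, and put
$$n=\lfloor N/21\rfloor,\qquad m=9n,\qquad r=\lfloor n/(4k)\rfloor.$$
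From $N\ge10^5k$ we get
$$n\ge N/22,\qquad r\ge N/(90k)>1000,\qquad4kr\le n.\tag{5}$$

### 4.1 The two fixed parts

Let $\mathcal Z=(\mathbb F^{n\times n})^r$. For $Z=(Z_1,\dots,Z_r)$, let $Z^{\mathrm v}$ be the $rn\times n$ matrix obtained by stacking the $Z_j$ vertically. Let $Z^{\mathrm h}=(Z_1|\cdots|Z_r)$. Define
$$\operatorname{wt}(Z)=\max\{\operatorname{rank}Z^{\mathrm v},\ \operatorname{rank}Z^{\mathrm h}\}.$$
This function has the properties required in Section 2.

**Lemma 6.** *There are $A_1,\dots,A_r\in\mathbb F^{m\times n}$ and $B_1,\dots,B_r\in\mathbb F^{n\times m}$ such that*
$$\max\Big\{\operatorname{rank}\sum_jA_jZ_j,\ \operatorname{rank}\sum_jZ_jB_j\Big\}>\operatorname{wt}(Z)/2\tag{6}$$
*whenever $1\le\operatorname{wt}(Z)\le4k$.*

*Proof.* Choose all entries independently and uniformly. Fix $Z$ of weight $\rho$, where $1\le\rho\le4k$.

Suppose that $\operatorname{rank}Z^{\mathrm v}=\rho$, and choose $\rho$ linearly independent columns of $Z^{\mathrm v}$. The corresponding columns of
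$$\sum_jA_jZ_j=(A_1|\cdots|A_r)\,Z^{\mathrm v}$$
are independent uniform vectors in $\mathbb F^m$. If instead $\operatorname{rank}Z^{\mathrm h}=\rho$, the same holds for $\rho$ rows of $\sum_jZ_jB_j$. Since $m-\rho\ge8n$, Lemma 2 shows in both cases that (6) fails for $Z$ with probability at most $2^\rho p^{-4n\rho}$.

Next we count the tuples $Z$ of weight $\rho$. The columns of all the $Z_j$ lie in one $\rho$-dimensional space, and so do their rows. Hence $Z_j=UD_jU'$ for some $U\in\mathbb F^{n\times\rho}$, $U'\in\mathbb F^{\rho\times n}$ and $D_j\in\mathbb F^{\rho\times\rho}$. Since $r\rho\le n$, there are at most $p^{2n\rho+r\rho^2}\le p^{3n\rho}$ such tuples.

The total probability of failure is thus at most $\sum_{\rho\ge1}(2p^{-n})^\rho<1$. ∎

Fix such matrices for the rest of this section.

### 4.2 The gluings

A gluing is now an arbitrary tuple $c=(C_1,\dots,C_r)$ of $n\times n$ matrices. Note that $N-20n\ge n\ge r$. For $a\in\mathbb F^{N-20n}$, put
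$$A(a)=\sum_{j=1}^ra_jA_j,\qquad B(a)=\sum_{j=1}^ra_jB_j,\qquad C(a)=\sum_{j=1}^ra_jC_j.$$
The remaining coordinates of $a$ serve only to make the order of the group exactly $p^N$.

Let $\Omega$ be the set of tuples
$$(a,x,y,u,z)\in\mathbb F^{N-20n}\times\mathbb F^m\times\mathbb F^n\times\mathbb F^n\times\mathbb F^m=\mathbb F^N.$$
Let $G_c$ be $\Omega$ with the product
$$\begin{aligned}&(a,x,y,u,z)\cdot_c(a',x',y',u',z')\\&\quad=\big(a+a',\ x+x',\ y+y',\ u+u'+B(a)x'+C(a)y',\ z+z'+A(a)y'\big).\end{aligned}\tag{7}$$

The correction terms in (7) are bilinear in $(a,x,y)$ and $(a',x',y')$, so they form a 2-cocycle. Hence $G_c$ is a group, and it is a central extension of one elementary abelian group by another. By (6), some $A_j$ or $B_j$ is nonzero. So $G_c$ is non-abelian and has class 2.

For $g=(a,x,y,u,z)$, induction gives
$$g^i=i\,g+\tbinom i2\,\big(0,0,0,\ B(a)x+C(a)y,\ A(a)y\big).$$
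Thus the exponent is $p$ for odd $p$, and it is 4 for $p=2$.

### 4.3 All gluings are equivalent

**Proposition 7.** *$G_c\equiv_kG_{c'}$ for all $c=(C_j)$ and $c'=(C'_j)$.*

*Proof.* Let $\mathcal S$ be the space of pairs $s=(P,Q)\in\mathbb F^{m\times n}\times\mathbb F^{n\times m}$. It acts on $\Omega$ by
$$\sigma_s(a,x,y,u,z)=(a,\ x+Py,\ y,\ u+Qz,\ z).$$
Let $g=(a,x,y,u,z)$ and $g'=(a',x',y',u',z')$. The elements $\sigma_s(g\cdot_cg')$ and $\sigma_s(g)\cdot_{c'}\sigma_s(g')$ can differ only in the fourth coordinate. Their fourth coordinates are, respectively,
$$\begin{aligned}&u+u'+B(a)x'+C(a)y'+Q\big(z+z'+A(a)y'\big),\\&u+Qz+u'+Qz'+B(a)(x'+Py')+C'(a)y'.\end{aligned}$$
Therefore
$$\sigma_s(g\cdot_cg')=\sigma_s(g)\cdot_{c'}\sigma_s(g')\iff\big(QA(a)-B(a)P\big)y'=\big(C'(a)-C(a)\big)y'.\tag{8}$$

Identify $\mathcal S^*$ with the space of pairs $(E,H)\in\mathbb F^{m\times n}\times\mathbb F^{n\times m}$, acting as $(P,Q)\mapsto\operatorname{tr}(QE)-\operatorname{tr}(PH)$. Let $t=2k$, and define
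$$LZ=\Big(\sum_jA_jZ_j,\ \sum_jZ_jB_j\Big),\qquad\gamma(Z)=\sum_j\operatorname{tr}\big((C'_j-C_j)Z_j\big).$$
Then
$$(LZ)(s)=\sum_j\operatorname{tr}\big((QA_j-B_jP)Z_j\big).$$

For $g=(a,x,y,u,z)$, let $W_g$ consist of the pairs $(E,H)$ in which all columns of $E$ are multiples of $z$ and all columns of $H$ are multiples of $y$. For $X\subseteq\Omega$, let $U_X$ be the span of the $y$-coordinates of its elements, and let $U'_X$ be the span of their $z$-coordinates. Then
$$W_X=\{(E,H):\operatorname{im}E\subseteq U'_X,\ \operatorname{im}H\subseteq U_X\}.$$
We check the hypotheses of Lemma 1.

(a) The action does not change $y$ or $z$. If $W_g$ annihilates $(P,Q)$, then $Py=0$ and $Qz=0$, so $\sigma_s(g)=g$.

(b) If $|X|\le k$ and $(E,H)\in W_X$, then both $E$ and $H$ have rank at most $k$. By (6), $LZ\ne0$ when $1\le\operatorname{wt}(Z)\le2k$. Also by (6), one component of $LZ$ has rank greater than $k$ when $2k<\operatorname{wt}(Z)\le4k$.

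(c) Let $s$ be good for $X$. The map $\sigma_s$ is injective, so it remains to show that for $g,g',g''\in X$ the two equations
$$g\cdot_cg'=g''\qquad\text{and}\qquad\sigma_s(g)\cdot_{c'}\sigma_s(g')=\sigma_s(g'')\tag{9}$$
are equivalent. Suppose that one of them holds. In either case, the last coordinate gives
$$A(a)y'=z''-z-z'\in U'_X.$$
Let $f$ be any row vector of length $n$, and put $Z_j=a_j\,y'f$ for $1\le j\le r$. Then $\operatorname{wt}(Z)\le1$ and
$$LZ=\big(A(a)y'f,\ \ y'fB(a)\big)\in W_X.$$
Since $s$ is good for $X$,
$$f\big(QA(a)-B(a)P\big)y'=f\big(C'(a)-C(a)\big)y'.$$
This holds for every $f$, so (8) gives $\sigma_s(g\cdot_cg')=\sigma_s(g)\cdot_{c'}\sigma_s(g')$. As $\sigma_s$ is injective, both equations in (9) hold. ∎

### 4.4 Few gluings are isomorphic

Let $e_1,\dots,e_N$ be the standard basis of $\Omega=\mathbb F^N$. In every $G_c$, the product is ordinary addition on the set of elements $(0,x,y,u,z)$. It is also ordinary addition on the set of elements $(a,0,0,0,0)$. Moreover,
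$$(0,x,y,u,z)\cdot_c(a,0,0,0,0)=(a,x,y,u,z).$$
So every element of $\Omega$ is the value of a word in the $e_i$ that does not depend on $c$.

Suppose that isomorphisms $G_c\to G$ and $G_{c'}\to G$ agree on all the $e_i$. Then they agree on $\Omega$. So $\cdot_c$ and $\cdot_{c'}$ coincide, and (7) gives $c=c'$. Hence each isomorphism type occurs for at most $|G|^N=p^{N^2}$ of the $p^{rn^2}$ tuples $c$.

By (5), $rn^2\ge1000N^2/484>2N^2$. Therefore
$$rn^2-N^2\ \ge\ \frac{rn^2}2\ \ge\ \frac{N^3}{2\cdot90\cdot484\,k}\ \ge\ \frac{N^3}{10^5k}.$$
So the groups $G_c$ have at least $p^{N^3/(10^5k)}$ isomorphism types. By Proposition 7, they are all $\equiv_k$-equivalent. Taking $k=\lfloor N/10^5\rfloor$ gives groups of WL dimension at least $\lfloor N/10^5\rfloor$.

The matching upper bound is standard. Spoiler pebbles a generating set, which has at most $N$ elements. If Duplicator's replies do not define an isomorphism, some word in the pebbled elements is trivial in exactly one of the two groups. Spoiler evaluates this word letter by letter using $O(1)$ further pebbles. So the dimension is at most $N+O(1)$. This completes the proof of Theorem B. ∎

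## 5. Consequences

The graphs of Theorem A are dense. Theorem B also gives sparse strongly regular examples.

**Corollary 8.** *For every $k\ge1$, there are non-isomorphic $\equiv_k$-equivalent Latin square graphs on $2^{O(k)}$ vertices.*

*Proof.* The Latin square graph of a group $G$ has the triples $(g,h,gh)$ as vertices. Two distinct triples are adjacent if they agree in some coordinate. By Theorem B, there are non-isomorphic groups $G\equiv_{3k}H$ of order $2^{3\cdot10^5k}$.

Duplicator simulates a pebble on $(g,h,gh)$ by three pebbles in the group game. Her strategy gives a bijection $\theta$ for the first of them and, for each $g$, a bijection $\theta_g$ for the second. She plays the bijection induced by $(g,h)\mapsto(\theta(g),\theta_g(h))$. Her reply to the third pebble, placed on $gh$, must be the product of the first two replies. So the two graphs are $\equiv_k$-equivalent.

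A clique not contained in a row, a column or a symbol class has at most four vertices. An isomorphism of the graphs would therefore give an isotopy of the multiplication tables, up to a permutation of the three coordinates. Permuting the coordinates of a group table gives an isotopic table, and isotopic groups are isomorphic [Al]. So the graphs are not isomorphic. ∎

**Corollary 9.** *With $q,d,k,\nu$ as in Theorem A, there are at least $q^{q^{d/20}}$ symmetric $2$-$(\nu,q^{2d-1},(q-1)q^{2d-2})$ designs whose incidence graphs are pairwise non-isomorphic and pairwise $\equiv_k$-equivalent.*

*Proof.* The last two parameters in (1) are equal, so the neighbourhoods in $\Gamma_c$ form such a design. Its incidence graph is the bipartite double of $\Gamma_c$, on $\Omega\times\{0,1\}$. Duplicator uses her bijection from Proposition 5 on both sides.

These graphs are connected. So an isomorphism between two of them that fixes $R\times\{0,1\}$ pointwise preserves the sides, and as in Section 3.4 it is the identity. Each isomorphism type thus occurs for at most $(2\nu)^{2\ell}\le q^{48d^2q^2}$ vectors $c$. Now apply (4). ∎

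Grochow and Levet [GL1] ask whether constant-dimensional WL identifies every coloured abelian group. It does not.

**Corollary 10.** *For $d\ge1000$, there is a 2-colouring of the elementary abelian group of order $2^d$ whose WL dimension is greater than $d/40$.*

*Proof.* Take $q=2$ in Section 3, and colour $(V,+)$ by $h_c$. Apply Lemma 1 with $\mathcal Z,L,\gamma,t$ as in Proposition 5, with the action $\tau_S$, and with $W_{(x,y,z)}=\{yb^{\mathsf T}:b\in\mathbb F^n\}$. Conditions (a) and (b) hold as before. Condition (c) follows from the additivity of $\tau_S$ and the proof of (3).

So the $2^K$ distinct colourings $h_c$ are all $\equiv_k$-equivalent. An isomorphism class contains at most $|\mathrm{GL}_d(2)|<2^{d^2}$ of them, and $d^2<K$ by (4). ∎

## References

- **[ABD]** A. Atserias, A. Bulatov, A. Dawar, Affine systems of equations and counting infinitary logic, *Theoret. Comput. Sci.* 410 (2009).
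- **[Al]** A. A. Albert, Quasigroups I, *Trans. Amer. Math. Soc.* 54 (1943).
- **[Ba]** L. Babai, On the complexity of canonical labeling of strongly regular graphs, *SIAM J. Comput.* 9 (1980).
- **[BIK]** A. E. Brouwer, F. Ihringer, W. M. Kantor, Strongly regular graphs satisfying the 4-vertex condition, arXiv:2107.00076.
- **[BS]** J. Brachter, P. Schweitzer, On the Weisfeiler–Leman dimension of finite groups, LICS 2020; arXiv:2003.13745.
- **[BW]** E. Ben-Sasson, A. Wigderson, Short proofs are narrow: resolution made simple, *J. ACM* 48 (2001).
- **[CFI]** J.-Y. Cai, M. Fürer, N. Immerman, An optimal lower bound on the number of variables for graph identification, *Combinatorica* 12 (1992).
- **[CGGP]** J. Cai, J. Guo, A. L. Gavrilyuk, I. Ponomarenko, A large family of strongly regular graphs with small Weisfeiler–Leman dimension, *Combinatorica* 45 (2025); arXiv:2312.00460.
- **[Do]** B. L. Douglas, The Weisfeiler–Lehman method and graph isomorphism testing, arXiv:1101.5211.
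- **[GG]** G. Glauberman, Ł. Grabowski, Groups with identical $k$-profiles, *Theory Comput.* 11 (2015).
- **[GK]** A. L. Gavrilyuk, V. V. Kabanov, Strongly regular graphs decomposable into a divisible design graph and a Hoffman coclique, arXiv preprint, June 2023.
- **[GL1]** J. A. Grochow, M. Levet, On the parallel complexity of group isomorphism via Weisfeiler–Leman, arXiv:2112.11487.
- **[GL2]** J. A. Grochow, M. Levet, On the descriptive complexity of groups without abelian normal subgroups, arXiv:2310.01007.
- **[Gr]** D. Grigoriev, Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity, *Theoret. Comput. Sci.* 259 (2001).
- **[He]** L. Hella, Logical hierarchies in PTIME, *Inform. and Comput.* 129 (1996).
- **[Hi]** G. Higman, Enumerating $p$-groups I: Inequalities, *Proc. London Math. Soc.* (3) 10 (1960).
- **[Ka]** V. V. Kabanov, A new construction of strongly regular graphs with parameters of the complement symplectic graph, *Electron. J. Combin.* 30(1) (2023), P1.25.
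- **[Si]** C. C. Sims, Enumerating $p$-groups, *Proc. London Math. Soc.* (3) 15 (1965).
- **[Wi]** J. B. Wilson, The threshold for subgroup profiles to agree is logarithmic, *Theory Comput.* 15 (2019).
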